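\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fc}{\mathfrak c}
\newcommand{\osc}{\operatorname{osc}}

\title{The KPZ fixed point with arbitrary initial data is a Markov random field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the KPZ fixed point started from arbitrary finitary initial data is a Markov random field in space-time: given its values near the boundary of a bounded open set, its restrictions to the set and to the complement are independent. The main step is that the heights in any open rectangle determine the directed landscape in that rectangle. This rests on a reconstruction estimate that is uniform in the initial data. As applications, we identify the $\sigma$-algebra generated by the heights in a box, and show that two approximations of the landscape which share one height function have the same limit.
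\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The 1986 paper of Kardar, Parisi and Zhang \cite{KPZ} gave its name to a large class of random growth models whose fluctuations are expected to have a common limit under the $1:2:3$ scaling. This limit, the KPZ fixed point $\fh_t(\cdot)$, was constructed by Matetski, Quastel and Remenik \cite{MQR} as a Markov process in $t$. The noise that drives it is the directed landscape $\cL$ of Dauvergne, Ortmann and Vir\'ag \cite{DOV}, a random continuous function on $\R^4_\uparrow=\{(x,s;y,t):s<t\}$. The two objects are related by the variational formula \cite{NQR}
\begin{equation}\label{eq:var}
\fh_t(y)=\sup_{x\in\R}\big(h_0(x)+\cL(x,0;y,t)\big).
\end{equation}

The lattice models in the class are Markov in a much stronger sense. In exponential last passage percolation, or in the stochastic six-vertex model, the heights on a thin collar around a region of space-time screen the inside from the outside. For the Gaussian free field the corresponding property survives in the continuum and underlies most of the theory. It is natural to ask whether it survives for the KPZ fixed point.

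Conditional independence does not pass to weak limits, and here there is a concrete obstruction. The landscape in the collar influences the heights on both sides. If the limiting heights in the collar did not reveal it, it could act as a hidden channel between inside and outside. We prove that there is no such channel. The initial data are those of \cite{SV}.

\begin{definition}[$T$-finitary]
A measurable function $h_0:\R\to\R\cup\{-\infty\}$, locally bounded above and not identically $-\infty$, is $T$-finitary if $(h_0(x)-x^2/T)/|x|\to-\infty$ as $|x|\to\infty$.
\end{definition}

For such data $\fh$ is finite and continuous on $\HH=\R\times(0,T)$. We state the main result informally; the full statement is Theorem \ref{thm:markov}.

\begin{theorem}[Markov field property]\label{thm:main}
Let $U$ be a bounded open set with closure in $\HH$. Given the values of $\fh$ in any neighbourhood of $\partial U$, the restrictions of $\fh$ to $U$ and to $\HH\setminus U$ are independent. For continuous deterministic initial data, the same holds across a vertical line.
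\end{theorem}

The hidden channel is removed by the following result, stated in full as Theorem \ref{thm:local}.

\begin{theorem}[Local reconstruction]\label{thm:main2}
For every open rectangle $R\subset\HH$, the restriction of $\fh$ to $R$ almost surely determines the $\cL$-length of every path in $R$.
\end{theorem}

Our starting point is the method of Tassopoulos and Sarkar \cite{TS}. They write a profile as a sequence of Pitman reflections across the Airy line ensemble, keep finitely many lines, and resample these by the Brownian Gibbs property. This bounds the probabilities of rare events by Brownian ones, uniformly in the initial data. They let the number of lines grow and obtain a sub-polynomial comparison for all events. We need a polynomial bound for one event, so we keep two lines and discard the others by monotonicity.

The event arises as follows. Cut time into slabs of thickness $\delta$, and resample the landscape in one slab without changing the observed heights. A value $\cL(p;q)$ then moves by about $\delta^{1/3}$ at most. It does not move at all if $\fh-\cL(p;\cdot)$ is constant in space near the geodesic from $p$ to $q$. Summing squares over $\delta^{-1}$ slabs, we need this to fail with probability $o(\delta^{1/3})$. Near a deterministic point it fails with probability of order $\delta^{1/3}$, which is not enough. However, a failure forces a Pitman reflection. After a reflection the profile dominates the increments of two Airy lines rather than one, which makes it harder for the geodesic to pass nearby. Theorem \ref{thm:peak} turns this into a polynomial gain.

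\subsection{Organisation of the paper}
Section \ref{sec:not} fixes notation and Section \ref{sec:pre} collects the known results that we use. Section \ref{sec:peak} proves the estimate on near-maxima at reflection points. In Section \ref{sec:rec} we resample the slabs in chronological order, using only heights in a window, and deduce Theorem \ref{thm:main2}. Section \ref{sec:markov} proves Theorem \ref{thm:main}. Applications are in Section \ref{sec:app} and open questions in Section \ref{sec:fut}. The chain of implications is
\[
\boxed{\begin{array}{c}\text{Near-maxima}\\ \text{Theorem \ref{thm:peak}}\end{array}}\to
\boxed{\begin{array}{c}\text{Finite window}\\ \text{Theorem \ref{thm:window}}\end{array}}\to
\boxed{\begin{array}{c}\text{Locality}\\ \text{Theorem \ref{thm:local}}\end{array}}\to
\boxed{\begin{array}{c}\text{Markov property}\\ \text{Theorem \ref{thm:markov}}\end{array}}.
\]

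\subsection{Related works}
For Markov random fields in the continuum see \cite{Roz}. Nualart and Pardoux \cite{NP} treated parabolic equations with additive white noise, where the noise can be read off from the solution by applying a differential operator. The landscape is instead a black noise, in time \cite{HP} and in the plane \cite{GGH}. We use the planar factorisation of Ganguly, Ginsburg and Himwich \cite{GGH} in the last step of the proof.

The spatial Brownian structure of $\fh$ has been studied extensively, see \cite{CH,SV,Dau,TS,TS2}. These results concern a fixed time.

Several works recover the landscape from partial data. Dauvergne and Vir\'ag \cite{DV2} use an infinite sequence of multi-path Busemann functions, and Rahman and Vir\'ag \cite{RV} use geodesic trees in infinitely many directions. Dauvergne and Zhang \cite{DZ} characterise the law of $\cL$ from the KPZ fixed point with all initial data. Closest to this paper is a programme announced by Basu and Bhatia \cite[Section 1.2]{BB}. It consists of a conditional independence statement for the landscape in regions cut out by their Peano curve, followed by a conditional variance argument showing that a geodesic tree together with its lengths determines $\cL$. All of these reconstructions are global. Theorem \ref{thm:main2} uses one height function and no geodesics, and it is local, which the Markov property requires. We have not found either of our theorems in the literature.

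Some further ideas are borrowed. Theorem \ref{thm:peak} is a non-sharp, finite-endpoint relative of Bhatia's estimate for atypical stars on an infinite geodesic \cite{Bha}. Comparison with stationary profiles follows \cite{CP}. Proving measurability by bounding a conditional variance is familiar from \cite{DMS}, and Lemma \ref{lem:swap} is an adapted variant of the covariance identity in \cite{Cha}. Section \ref{sec:markov} uses the rectangle property of communication protocols \cite{KN}.

\section{Notation}\label{sec:not}

Brownian motions and bridges have rate two unless stated otherwise. We write $\osc_I\phi=\sup_I\phi-\inf_I\phi$. The relation $\phi\preceq\psi$ on an interval means that $\psi-\phi$ is non-decreasing there. The max-plus support of $f$ is $\{f>-\infty\}$, and $f_t$ is the evolution of $f$ under \eqref{eq:var}. The letter $\fc$ denotes a finite random constant.

The initial data $h_0$ may be random. They are always independent of $\cL$ and almost surely $T$-finitary. For $V\subset\HH$ let $\cH_V=\sigma(\fh_t(z):(z,t)\in V)$. All $\sigma$-algebras are completed. We use the \emph{two-copy criterion}: a random variable is $\mathcal G$-measurable if it takes the same value, almost surely, on two copies of the system that are conditionally independent given $\mathcal G$.

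The quantitative estimates involve integers $m\ge4$ and $K\ge3$, a large integer $W$, and
\begin{equation}\label{eq:par}
M=W^m,\qquad \kappa=M^{-1},\qquad \delta=M^{-K}.
\end{equation}
We write $a\lesssim b$ if $a\le M^Cb$ for all $W\ge W_0(m,K)$. Here $C$ is an \emph{absolute} constant; in particular it does not depend on $m$ or $K$. A quantity is \emph{negligible} if it is $O_{m,K,A}(M^{-A})$ for every $A$. An event is negligible if its probability is.

\section{Preliminaries}\label{sec:pre}

\subsection{The directed landscape}
We use the following facts from \cite{DOV}. The landscape satisfies the metric composition law and is independent over disjoint time intervals. Its law is invariant under translations and $1:2:3$ scaling, and under $x\mapsto-x$ \cite[Proposition 1.23]{DV1}. The law of
\[
\cR(x,s;y,t)=\cL(x,s;y,t)+\frac{(x-y)^2}{t-s}
\]
is invariant under shears. For times in a bounded interval,
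\begin{equation}\label{eq:shape}
|\cR(x,s;y,t)|\le\fc\,(t-s)^{1/3}\log^2\big((2+|x|+|y|)(2+(t-s)^{-1})\big).
\end{equation}
If $u,u'$ lie in a fixed compact subset of $\R^4_\uparrow$ and differ by $\xi$ in space and $\tau$ in time, then
\begin{equation}\label{eq:mod}
|\cR(u)-\cR(u')|\le\fc\big(\xi^{1/2}\log(2+\xi^{-1})+\tau^{1/3}\log(2+\tau^{-1})\big).
\end{equation}
In both bounds $\E a^{\fc^{3/2}}<\infty$ for some $a>1$ \cite[Corollary 10.7, Proposition 1.6]{DOV}.

The quadrangle inequality says that $\cL(x,s;\cdot,t)\preceq\cL(x',s;\cdot,t)$ for $x\le x'$. Consequently, if the supremum defining $f_t(z)$ is attained in $[x_1,x_2]$ for every $z\in J$, then
\begin{equation}\label{eq:sand}
\cL(x_1,0;\cdot,t)\preceq f_t\preceq\cL(x_2,0;\cdot,t)\quad\text{on }J.
\end{equation}
Each half of \eqref{eq:sand} needs only the corresponding bound on the maximisers.

The length $|\pi|$ of a continuous path $\pi$ is the infimum of $\sum_i\cL(\pi(t_i),t_i;\pi(t_{i+1}),t_{i+1})$ over partitions of its time interval. Any two points at different times are joined by a geodesic, that is, a path whose length is the value of $\cL$ between them.

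\begin{lemma}\label{lem:apriori}
Fix $|y|\le W$. There is $\varepsilon=M^C\delta^{2/3}$ such that the following hold outside a negligible event, for all times in $[0,1]$.
\begin{enumerate}
\item[(i)] $|\cR(x,s;z,t)|\le W^{1/2}(1+|x|+|z|)^{1/2}$ for all $x,z$. Geodesics with endpoints in $[-4W,4W]$ stay within $O(W^{1/2})$ of the segment joining their endpoints.
\item[(ii)] If $u,u'$ have spatial coordinates in $[-4W,4W]$ and durations at least $\kappa$, then $|\cL(u)-\cL(u')|\lesssim\xi^{1/2}+\tau^{1/3}+\delta^{1/3}$.
\item[(iii)] Let $f$ be upper semicontinuous with non-empty max-plus support in $[-2W,2W]$. For $r\ge\kappa$ and $|z|\le W/2$, every maximiser of $f_r+\cL(\cdot,r;z,r+\delta)$, over $\R$ or over $[-W,W]$, is within $\varepsilon$ of $z$.
\item[(iv)] $|\cL(0,0;y,1)-\cL(0,\kappa;y,1-\kappa)|\le M^{-1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part of (i) is \eqref{eq:shape}. A detour at distance $d$ from the segment loses at least $4d^2$ in the parabolic terms, which gives the second part.

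For (ii), cover the region by $M^{O(1)}$ boxes, map each into a fixed compact set by the symmetries, and apply \eqref{eq:mod} with a union bound. The parabolic term is Lipschitz with constant $\lesssim1$.

In (iii), a maximiser $x$ over $\R$ lies on a geodesic from $[-2W,2W]\times\{0\}$, so in both cases $|x|\le3W$. By (ii), $|f_r(x)-f_r(z)|\lesssim|x-z|^{1/2}+\delta^{1/3}$. Comparing the values at $x$ and $z$ and using \eqref{eq:shape} gives $(x-z)^2/\delta\lesssim|x-z|^{1/2}+\delta^{1/3}$. Hence $|x-z|\lesssim\delta^{2/3}$.

For (iv), the parabolic terms differ by at most $3W^2\kappa\le3M^{-1/2}$. After a shear, the remaining difference has the law of $\cR(0,0;0,1)-\cR(-\kappa y,\kappa;\kappa y,1-\kappa)$. Now apply \eqref{eq:mod}.
\end{proof}

An \emph{$\fh$-geodesic} is a path whose length equals the increment of $\fh$ between its endpoints. Every maximiser of $\fh_s+\cL(\cdot,s;z,t)$ lies on an $\fh$-geodesic to $(z,t)$, which can be extended back to any earlier positive time.

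\begin{lemma}\label{lem:geo}
Let $0<s_0<t_0<T$, where $s_0=0$ is allowed if $h_0$ is continuous and real-valued. Let $B\subset\R\times[s_0,t_0]$ be compact. Almost surely:
\begin{enumerate}
\item[(i)] geodesics of duration $\tau$ with endpoints in $B$ stay within $\fc\tau^{1/2}$ of the segment joining their endpoints;
\item[(ii)] the $\fh$-geodesics from time $s_0$ to points of $B$ are uniformly bounded and satisfy $|\pi(r)-\pi(r')|\le\fc|r-r'|^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:shape} as above. By \eqref{eq:shape} and the finitary condition, $\fh_{s_0}(x)\le\theta x^2+\fc$ for some $\theta<1/(t_0-s_0)$. Hence the starting points of the paths in (ii) are bounded, and by (i) so are the paths. Since $\fh$ is bounded on compacts, $\cL(\pi(r),r;\pi(r'),r')\ge-\fc$. Then \eqref{eq:shape} gives the modulus.
\end{proof}

\subsection{The landscape in a rectangle}
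For an open rectangle $R$ and $p,q\in\overline R$, let $\cL_R(p;q)$ be the supremum of the lengths of paths from $p$ to $q$ that lie in $R$ except possibly at their endpoints. Let $\cF_R=\sigma(\cL_R(p;q):p,q\in R)$. Throughout, $\tau_n=8^{-n}$.

\begin{lemma}\label{lem:length}
Let $\cL,\cL'$ be two realisations of the landscape. Suppose that for each compact $B\subset R$ and all large $n$, with $\tau=\tau_n$,
\[
|(\cL-\cL')(x,s;x',s+\tau)|\le4\tau^2\quad\text{whenever }(x,s)\in B,\ s\in\tau\Z,\ |x-x'|\le\tau^{1/3}/5.
\]
Then every path lying in $R$, except possibly at its endpoints, has the same length in $\cL$ and in $\cL'$.
\end{lemma}

\begin{proof}
Length is additive, and by \eqref{eq:shape} very short pieces have length at most $o(1)$. Together with the continuity of $\cL$, this gives $|\pi|_{[s,t]}|=\lim|\pi|_{[s',t']}|$ as $s'\downarrow s$ and $t'\uparrow t$. So we may assume that $\pi$ lies in $R$ and has dyadic end times. Its length is then the decreasing limit of the sums over the partitions $\tau_n\Z$.

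Suppose this limit is finite for $\cL$. The reverse triangle inequality and \eqref{eq:shape} bound every summand below by $-\fc$, so all steps of $\pi$ are at most $\fc\tau^{1/2}$. The sums for $\cL$ and $\cL'$ therefore differ by $O(\tau)$. Exchanging the roles of $\cL$ and $\cL'$ finishes the proof.
\end{proof}

By Lemma \ref{lem:geo}(i), $\cL_R=\cL$ on the short-range pairs in this lemma when $n$ is large. The two-copy criterion thus shows that $\cF_R$ is generated by rational $p,q$. It also shows that $\cL_{R'}(p;q)$ is $\cF_R$-measurable for every rectangle $R'\subset R$ and all $p,q\in\overline{R'}$.

We need the part of the black noise theorem of \cite[Sections 1.7 and 7]{GGH} which says that these $\sigma$-algebras form a two-dimensional noise.

\begin{theorem}[\cite{GGH}]\label{thm:noise}
If an open rectangle $R$ is cut by a horizontal or vertical line into open rectangles $R_1,R_2$, then $\cF_{R_1}$ and $\cF_{R_2}$ are independent and together generate $\cF_R$.
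\end{theorem}

By iteration, the cells of a grid carry mutually independent $\sigma$-algebras.

\subsection{Airy line ensemble and the Brownian Gibbs property}\label{sec:airy}
Let $\cA=(\cA_1>\cA_2>\cdots)$ be the parabolic Airy line ensemble. The process $(\cA_i(z)+z^2)_i$ is stationary. We write $\cA[(u,k)\to(z,j)]$ for the last passage value from line $k$ at time $u$ to line $j$ at time $z$. We use three results.

\smallskip
\emph{Coupling} \cite[Definition 1.2]{DOV}. The sheet $\mathcal S=\cL(\cdot,0;\cdot,1)$ can be coupled with $\cA$ so that $\mathcal S(0,\cdot)=\cA_1$ and, for rational $x>0$ and rational $z,z'$,
\begin{equation}\label{eq:coupling}
\mathcal S(x,z)-\mathcal S(x,z')=\cA[p_k\to(z,1)]-\cA[p_k\to(z',1)]
\end{equation}
for all large $k$. Here $p_k=(-\sqrt{k/(2x)},k)$.

\smallskip
\emph{Gibbs property and monotonicity} \cite{CH}. Given $\cA$ off $\{1,2\}\times(a,b)$, the pair $(\cA_1,\cA_2)$ on $[a,b]$ consists of independent Brownian bridges conditioned to avoid each other and $\cA_3$. This law decreases stochastically when the endpoints or the lower barrier are lowered \cite[Lemmas 2.6 and 2.7]{CH}.

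\smallskip
\emph{Brownian comparison} \cite[Corollary 1.2]{Dau}. The increments of $(\cA_1,\cA_2)$ on $[0,1]$ have a bounded density against those of two independent Brownian motions. By stationarity, the same bound holds on $[a,a+1]$ against Brownian motions with drift $-2a$.

\subsection{The Pitman transform and stationary pairs}\label{sec:pair}
Let $B_1,B_2$ be independent two-sided Brownian motions with drifts $-\theta$ and $\theta$, where $\theta>0$. Set
\[
X=B_2-B_1,\qquad D(z)=\sup_{u\le z}X(u),\qquad G^-=B_1,\qquad G^+=B_1+D,\qquad Q=D-X.
\]
By the Brownian Burke theorem \cite{OY}, $G^+-G^+(0)$ is a Brownian motion with drift $\theta$. Moreover, $Q(b)$ is exponential with rate $\theta$ and is independent of $(G^+(z)-G^+(b))_{z\le b}$.

The pair $(G^-,G^+)$ is a two-point marginal of the stationary horizon. When both profiles evolve under one independent landscape, the joint law of their spatial increments is preserved \cite[Theorem 2.1]{BSS}.

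\section{Near-maxima at reflection points of the Airy sheet}\label{sec:peak}

In this section we bound the probability that a geodesic passes close to a point where two profiles separate. Fix $r\in[\kappa,1-\kappa]$ and $|y|,|b|\le W$. Fix also $x_-\in[-3W,-2W]$ with $r^{-2/3}x_-\in\Z$, and set
\[
g=\cL(0,0;\cdot,r),\qquad g^-=\cL(x_-,0;\cdot,r),\qquad Z=\cL(\cdot,r;y,1).
\]
For $\delta^{1/3}\le\eta\le1$ let $I=[b-\eta^2,b]$.

\begin{theorem}\label{thm:peak}
There is an absolute constant $c>0$ such that
\[
\PP\Big(g-g^-\text{ is not constant on }I,\ \ \sup_{\R}(g+Z)\le(g+Z)(b)+\eta\Big)\lesssim\eta^{3+c}.
\]
\end{theorem}

The left of $b$ will contribute $\eta^2$ and the right $\eta^{1+c}$. We begin with the Brownian estimate responsible for the gain.

\begin{lemma}\label{lem:gain}
Let $M\le\Lambda\lesssim1$, $a_1>a_2$ and $\zeta\ge\delta^{1/3}$. Let $(\beta_1,\beta_2)$ be Brownian bridges on $[0,2\kappa]$ from $(a_1,a_2)$ to $(a_1-\Lambda\kappa,a_2-\Lambda\kappa)$, conditioned not to meet. Let $\beta$ be an independent Brownian motion from $0$ whose drift is at most $\Lambda$ in absolute value. There is an absolute $c>0$ such that, uniformly in $a_1,a_2$,
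\[
\PP\big(\beta_i(z)-a_i+\beta(z)\le\zeta\text{ for all }z\le\kappa,\ i=1,2\big)\lesssim\zeta^{1+c}.
\]
\end{lemma}

\begin{proof}
Put $S=(\beta_1+\beta_2-a_1-a_2)/2$, $P=(\beta_1-\beta_2)/2$ and $p=P(0)$. Then $S$ is a rate one bridge, and $P$ is an independent rate one bridge from $p$ to $p$ conditioned to stay positive. The event in the lemma is
\begin{equation}\label{eq:cone}
|P(z)-p|\le N(z):=\zeta-S(z)-\beta(z)\quad\text{for all }z\le\kappa.
\end{equation}
On $[0,\kappa]$ the law of $S$ has density at most $\sqrt2$ against a rate one Brownian motion with drift $-\Lambda/2$. We may therefore take $N$ to be a rate three Brownian motion from $\zeta$, independent of $P$, with drift at most $2\Lambda$ in absolute value.

The killed heat kernel is the free one multiplied by $1-e^{-2xp/t}$, which increases in $x$. Hence $dP=dw+v\,dz$, where $w$ is a standard Brownian motion and $v\ge(p-P)/(2\kappa-z)$. In particular $v\ge-M$ while \eqref{eq:cone} holds and $N\le1$.

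Let $\ell\le\ell_*=c_1/\Lambda$, where $c_1\le1/2$ will be a small absolute constant. Start from a stopping time before $\kappa$ at which $N=\ell$. The probability that $N$ leaves $(0,2\ell)$ at the top is at most $1/2+Cc_1$. With probability at least an absolute $c_0>0$, three things happen together: $N$ leaves at the top, this takes time at least $\ell^2$, and $w$ increases by at least $5\ell$ over the first $\ell^2$ units of time.

On that event, $N$ cannot reach $2\ell$ by time $\kappa$ with \eqref{eq:cone} intact. Otherwise $P$ would increase by at least $5\ell-M\ell^2>4\ell$ while remaining in $[p-2\ell,p+2\ell]$. Choose $c_1$ with $Cc_1\le c_0/2$. The conditional probability of doubling $N$ by time $\kappa$ without violating \eqref{eq:cone} is then at most $(1-c_0)/2=:2^{-1-c}$.

Apply this at the levels $\ell=2^j\zeta$. The probability of reaching the last such level below $\ell_*$ with \eqref{eq:cone} intact is at most $(2\zeta/\ell_*)^{1+c}\lesssim\zeta^{1+c}$. (If $\zeta>\ell_*$ the lemma is trivial.) The only other way for \eqref{eq:cone} to hold is that $N$ stays in $[0,\ell_*]$ until time $\kappa$. This has probability $O(e^{-c'\kappa/\ell_*^2})$, which is negligible.
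\end{proof}

Next we treat the left of $b$.

\begin{lemma}\label{lem:left}
Let $\beta$ be a two-sided Brownian motion, independent of $\cL$, with drift $\lesssim1$ in absolute value. The event
\[
\mathsf{Left}=\Big\{g-g^-\text{ is not constant on }I,\ \ \sup_{[b-\kappa,b]}(g+\beta)\le(g+\beta)(b)+\eta\Big\}
\]
has probability $\lesssim\eta^2$.
\end{lemma}

\begin{proof}
Take an independent stationary pair with $\theta=M^3$, normalised to vanish at $0$, and evolve it to time $r$. Outside a negligible event, Lemma \ref{lem:apriori}(i) holds and $|G^\pm(x)\mp\theta x|\le M(1+|x|)$ for all $x$. Let $|z|\le2W$. Then $G^+(x)+\cL(x,0;z,r)$ is at most $O(M)$ for $x\le0$, and is at least $\theta-O(MW^2)$ at $x=1$. So its maximisers are positive. Comparing $x\ge x_-$ with $x=x_--1$ shows in the same way that the maximisers for $G^-$ lie to the left of $x_-$. By \eqref{eq:sand},
\[
G^-_r\preceq g^-\preceq g\preceq G^+_r\quad\text{on }[-2W,2W].
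\]

On $\mathsf{Left}$ it follows that $G_r^+-G_r^-$ is not constant on $I$. Also $G_r^+(z)-G_r^+(b)\le g(z)-g(b)$ for $z\in[b-\kappa,b]$. By invariance, $\PP(\mathsf{Left})$ is at most a negligible term plus
\[
\PP\Big(D\text{ is not constant on }I,\ \ \sup_{[b-\kappa,b]}(G^++\beta)\le(G^++\beta)(b)+\eta\Big).
\]
If $D$ is not constant on $I$, then $Q(b)\le\osc_IX$. This is at most $M^C\eta$ outside a negligible event. The event $\{Q(b)\le M^C\eta\}$ has probability at most $\theta M^C\eta\lesssim\eta$, and by the Burke theorem it is independent of the second event. The second event has probability $\lesssim\eta$, because a Brownian motion with drift $\lambda$ stays below $\eta$ for time $\kappa$ with probability $O(\eta(\kappa^{-1/2}+|\lambda|))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:peak}]
We may assume $\eta^2\le\kappa$, since otherwise the bound is trivial. The function $Z$ is a rescaled copy of $\cA_1$ and is independent of $(g,g^-)$. We restrict the supremum to $[b-\kappa,b+\kappa]$. By the Brownian comparison, at the cost of an absolute factor we may then replace $Z$ by a process $\beta$ as in Lemma \ref{lem:left}. Call the resulting event $\mathsf E$, so that $\mathsf E\subset\mathsf{Left}$.

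Apply \eqref{eq:coupling} to $\cL(\cdot,0;\cdot,r)$, translated so that $x_-$ is the origin. We obtain a line ensemble $A_i(z)=r^{1/3}\cA_i(r^{-2/3}(z-x_-))$ with the Brownian Gibbs property and with $A_1=g^-$. On a countable dense set, each increment of $g$ equals that of $F_1^k$ for large $k$, where $F_j^k(z)=A[p_k\to(z,j)]$ and the $p_k$ are rescaled accordingly. In particular, the increments of $g$ on $(-\infty,b]$ are determined by $A$ on $(-\infty,b]$.

Suppose $g-A_1$ takes different values at points $z_1<z_2$ of $I$, which we take in the dense set. Metric composition gives the Pitman formula
\[
F_1^k(z)-A_1(z)=\max_{u\le z}\big(F_2^k(u)-A_1(u)\big).
\]
For large $k$ the maximum for $z=z_2$ is therefore attained at some $u\in[z_1,z_2]$. For $z\ge b$, follow line $2$ from $u$ to $z$ and then jump to line $1$. This gives
\[
F_1^k(z)\ge F_2^k(u)+A_2(z)-A_2(u)=F_1^k(z_2)+A_1(u)-A_1(z_2)+A_2(z)-A_2(u).
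\]
Let $k\to\infty$ and use also $A_1\preceq g$. We find that for all $z\ge b$,
\begin{equation}\label{eq:twoline}
g(z)-g(b)\ge\max_{i=1,2}\big(A_i(z)-A_i(b)\big)-\osc_IA_1-\osc_IA_2-\osc_Ig.
\end{equation}

By the Brownian comparison and Lemma \ref{lem:apriori}(ii), outside a negligible event the three oscillations are $\lesssim\eta$, and the event
\[
\mathsf{End}=\{A_i(b+2\kappa)\ge A_i(b)-\Lambda\kappa,\ i=1,2\}
\]
holds with $\Lambda=M^C$. So up to a negligible event, $\mathsf E\subset\mathsf{Left}\cap\mathsf{End}\cap\mathsf{Right}$. Here, for some $\zeta=M^C\eta$,
\[
\mathsf{Right}=\big\{A_i(z)-A_i(b)+\beta(z)-\beta(b)\le\zeta\text{ for }z\in[b,b+\kappa],\ i=1,2\big\}.
\]

Condition on $A$ off $\{1,2\}\times(b,b+2\kappa)$ and on the increments of $\beta$ to the left of $b$. This determines $\mathsf{Left}$ and $\mathsf{End}$. The event $\mathsf{Right}$ is decreasing in $(A_1,A_2)$. On $\mathsf{End}$, its conditional probability can therefore only increase if we remove the barrier $A_3$ and lower the right endpoints to $A_i(b)-\Lambda\kappa$. By Lemma \ref{lem:gain} it is $\lesssim\eta^{1+c}$. Lemma \ref{lem:left} completes the proof.
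\end{proof}

\section{Reconstruction of the landscape from a window of heights}\label{sec:rec}

In this section we first recover one value of $\cL$ approximately from a finite window. We then rescale to obtain an exact local statement.

Conditioning on the heights in a window makes different time slabs dependent, so the Efron--Stein inequality does not apply. The following identity replaces it.

\begin{lemma}\label{lem:swap}
Let $(\mathcal G_k)$ be a filtration. For $0\le k<n$ let $\omega_k,\omega_k'$ be $\mathcal G_{k+1}$-measurable. Assume that they are exchangeable given $\mathcal G_k$, and that $\omega_k$ is independent of $\mathcal G_k$. Let $\xi$ be a copy of the sequence $\omega$, independent of everything else, and let $\Phi(\omega)$ be square integrable. Put
\begin{align*}
a_k&=\Phi(\omega_{<k},\omega_k,\xi_{>k}),&\tilde a_k&=\Phi(\omega_{<k},\omega_k',\xi_{>k}),\\
a_k'&=\Phi(\omega'_{<k},\omega_k,\xi_{>k}),&\tilde a_k'&=\Phi(\omega'_{<k},\omega_k',\xi_{>k}).
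\end{align*}
Each of the four sequences appearing here has the law of $\omega$, and
\[
\E\big(\Phi(\omega)-\Phi(\omega')\big)^2=\sum_k\E\big[(a_k-\tilde a_k)(a_k'-\tilde a_k')\big].
\]
\end{lemma}

\begin{proof}
Each of $\omega_k,\omega_k'$ is independent of $\mathcal G_k$ and has the law of $\xi_k$. This gives the first claim. Let $u_k=\E(\Phi(\omega_{<k},\xi_{\ge k})-\Phi(\omega'_{<k},\xi_{\ge k}))^2$. For the same reason,
\[
u_k=\E(a_k-a_k')^2=\E(\tilde a_k-\tilde a_k')^2.
\]
By exchangeability, $u_{k+1}=\E(a_k-\tilde a_k')^2=\E(\tilde a_k-a_k')^2$. Averaging the two expressions for each and subtracting gives $u_{k+1}-u_k=\E[(a_k-\tilde a_k)(a_k'-\tilde a_k')]$. Now sum over $k$, noting that $u_0=0$.
\end{proof}

\begin{theorem}\label{thm:window}
For every $A>0$ there is $C_A<\infty$ with the following property. For every integer $W\ge1$ and $|y|\le W/4$ there is a Borel functional $\Theta_{W,y}$ such that
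\[
\PP\Big(\big|\cL(0,0;y,1)-\Theta_{W,y}\big(f_t(z):|z|\le W,\ 0<t\le1\big)\big|>W^{-A}\Big)\le C_AW^{-A}
\]
for every upper semicontinuous $f$ with non-empty max-plus support in $[-2W,2W]$. The functional does not depend on $f$.
\end{theorem}

\begin{proof}
We use the parameters \eqref{eq:par} with $m\ge4A+8$. The absolute constant $K$ is chosen in Step 3, and we may assume that $W$ is large.

\medskip
\noindent\textbf{Step 1: Resampling.}
Let $t_k=k\delta$ and $\omega_k=\cL(\cdot,t_k;\cdot,t_{k+1})$ for $0\le k<n=1/\delta$. Call $k$ \emph{inner} if $[t_k,t_{k+1}]\subset[\kappa,1-\kappa]$. For $\phi\in C[-W,W]$ and a sheet $\omega$, define
\[
Y(\phi,\omega)(z)=\max_{|x|\le W}\big(\phi(x)+\omega(x,z)\big),\qquad|z|\le W/2.
\]
Choose a Borel kernel $\mathsf K(\phi,\psi,\cdot)$ which, for each deterministic $\phi$, is a conditional law of $\omega_0$ given $Y(\phi,\omega_0)=\psi$. Such a jointly measurable version exists by disintegration of kernels on Polish spaces.

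For inner $k$, let $\phi_k=f_{t_k}|_{[-W,W]}$ and $Y_k=Y(\phi_k,\omega_k)$. Sample $\omega_k'$ from $\mathsf K(\phi_k,Y_k,\cdot)$ using fresh randomness. For the other $k$ let $\omega_k'=\omega_k$.

Let $\mathcal G_k=\sigma(\omega_j,\omega_j':j<k)$. Then $\omega_k$ is independent of $\mathcal G_k$ and $\phi_k$ is $\mathcal G_k$-measurable. Hence, for inner $k$, the sheets $\omega_k,\omega_k'$ are independent and identically distributed given $\mathcal G_k$ and $Y_k$. In particular $Y(\phi_k,\omega'_k)=Y_k$ almost surely. Lemma \ref{lem:swap} applies to
\[
\Phi(\omega)=\sup\Big\{\sum_k\omega_k(x_k,x_{k+1}):x_0=0,\ x_n=y\Big\}=\cL(0,0;y,1).
\]
Each of the four sequences in that lemma has the law of a landscape observed at the times $t_k$. So Lemma \ref{lem:apriori}, at those times, and Theorem \ref{thm:peak} apply to each of them.

\medskip
\noindent\textbf{Step 2: The effect of one slab.}
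Fix an inner $k$. In any landscape, Lemma \ref{lem:apriori}(i) and (ii) give
\[
\Big|\cL(0,0;y,1)-\max_z\big(\cL(0,0;z,t_k)+\cL(z,t_{k+1};y,1)\big)\Big|\lesssim\delta^{1/3}
\]
outside a negligible event. The maximum does not involve the $k$th slab. Therefore, outside a negligible event,
\begin{equation}\label{eq:size}
|a_k-\tilde a_k|+|a_k'-\tilde a_k'|\lesssim\delta^{1/3}.
\end{equation}

We next show that $a_k=\tilde a_k$ with high probability. Work in the landscape $(\omega_{\le k},\xi_{>k})$, and define $g,g^-,Z$ as in Section \ref{sec:peak} with $r=t_k$. Put $g^+=\cL(-x_-,0;\cdot,t_k)$ and $Z^+=\cL(\cdot,t_{k+1};y,1)$. Choose $x,z$ with
\[
a_k=g(x)+\omega_k(x,z)+Z^+(z),
\]
and let $x'$ maximise $\phi_k+\omega_k'(\cdot,z)$ over $[-W,W]$. By Lemma \ref{lem:apriori}(i) and (iii), outside a negligible event $|x|,|z|\le W/3$ and both $x$ and $x'$ are within $\varepsilon$ of $z$.

Suppose that $g-f_{t_k}$ equals a constant $d$ on $J=[x-2\varepsilon,x+2\varepsilon]$. Then
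\begin{align*}
\tilde a_k&\ge g(x')+\omega_k'(x',z)+Z^+(z)=d+Y_k(z)+Z^+(z)\\
&\ge d+\phi_k(x)+\omega_k(x,z)+Z^+(z)=a_k.
\end{align*}
By \eqref{eq:sand}, $g^-\preceq f_{t_k}\preceq g^+$. So $g-f_{t_k}$ is constant on $J$ whenever both $g-g^-$ and $g^+-g$ are. This is the step that removes all dependence on $f$.

Suppose that $g-g^-$ is not constant on $J$, and take $b\in\varepsilon\Z\cap[x+2\varepsilon,x+3\varepsilon]$. Since $x$ maximises $g+Z$, Lemma \ref{lem:apriori}(ii) shows that the event of Theorem \ref{thm:peak} holds at $b$ for a suitable $\eta=M^C\delta^{1/3}$ with $\eta^2\ge5\varepsilon$. (We take $K$ large enough that $\eta\le1$.) There are $\lesssim\delta^{-2/3}$ possible values of $b$. The case of $g^+-g$ is the mirror image. By exchangeability,
\begin{equation}\label{eq:rare}
\PP(a_k\ne\tilde a_k)=2\PP(a_k>\tilde a_k)\lesssim\delta^{-2/3}\delta^{(3+c)/3}=\delta^{(1+c)/3}.
\end{equation}

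\medskip
\noindent\textbf{Step 3: Combining the slabs.}
The four variables in Lemma \ref{lem:swap} have fourth moments $\lesssim1$. By the Cauchy--Schwarz inequality, negligible events contribute negligibly to the sum in that lemma. The terms with $k$ not inner vanish. By \eqref{eq:size} and \eqref{eq:rare},
\[
\E\big(\Phi(\omega)-\Phi(\omega')\big)^2\le M^C\delta^{-1}\delta^{2/3}\delta^{(1+c)/3}=M^{C-Kc/3}.
\]
Both $C$ and $c$ are absolute, so we can fix $K$ to make this at most $M^{-2}$.

Let $X'$ be the value from $(0,\kappa)$ to $(y,1-\kappa)$ obtained by composing the inner sheets $\omega'_k$. Lemma \ref{lem:apriori}(iv) and Chebyshev's inequality give
\[
\PP\big(|\cL(0,0;y,1)-X'|>2M^{-1/4}\big)=O(M^{-1}).
\]
The conditional law of $X'$ given $\cL$ is a Borel function of the data $(\phi_k,Y_k)_{k\text{ inner}}$, and this function does not involve $f$. Let $\Theta$ be the lowest median of that law. If $|\cL(0,0;y,1)-\Theta|>2M^{-1/4}$, then with conditional probability at least $1/2$ the same holds with $X'$ in place of $\Theta$. Hence $\PP(|\cL(0,0;y,1)-\Theta|>2M^{-1/4})=O(M^{-1})$.

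Finally, by Lemma \ref{lem:apriori}(iii), outside a negligible event $Y_k=f_{t_{k+1}}|_{[-W/2,W/2]}$ for all inner $k$. Substituting these heights for the $Y_k$ in $\Theta$ defines $\Theta_{W,y}$.
\end{proof}

The error in Theorem \ref{thm:window} decays faster than any power, so it can be summed over the steps of a path.

\begin{theorem}\label{thm:local}
Let $(\fh,\cL)$ and $(\fh',\cL')$ be two KPZ fixed points with their landscapes, coupled in any way and with possibly different initial data. Let $R\subset\HH$ be an open rectangle. Almost surely on the event that $\fh-\fh'$ is constant on $R$, every path in $R$ has the same length in $\cL$ and in $\cL'$. In particular, $\cF_R\subset\cH_R$.
\end{theorem}

\begin{proof}
Fix a compact $B\subset R$. Let $\tau=\tau_n$ and $W=2^n=\tau^{-1/3}$. Consider the triples $(x,x',s)$ with $(x,s)\in B$, $s\in\tau\Z$, $x,x'\in\tau^5\Z$ and $|x-x'|\le\tau^{1/3}/4$. There are $O(W^{33})$ of them. For each, define
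\[
f(u)=\tau^{-1/3}\big(\fh_s(x+\tau^{2/3}u)-\fh_s(x)\big)\quad\text{for }|u|\le2W,
\]
and $f=-\infty$ elsewhere. This profile is independent of the landscape after time $s$. Apply Theorem \ref{thm:window} to the rescaled landscape on $[s,s+\tau]$, with $A=40$ and $y=\tau^{-2/3}(x'-x)$. By the Borel--Cantelli lemma, almost surely for all large $n$, every $\cL(x,s;x',s+\tau)$ is within $\tau^2$ of its estimate.

By Lemma \ref{lem:geo}(ii), the relevant maximisers move by at most $\fc\tau^{1/2}$, which is much less than $\tau^{1/3}$. So for large $n$, the evolution of $f$ on the observation window is just the rescaling of $\fh-\fh_s(x)$ on $[x-\tau^{1/3},x+\tau^{1/3}]\times(s,s+\tau]$. This window lies in $R$. The same holds for $(\fh',\cL')$, with the same functionals. If $\fh-\fh'$ is constant on $R$, the two estimates coincide, and so $|\cL-\cL'|\le2\tau^2$ at all our triples.

Next apply \eqref{eq:mod} to the rescaled sheets, with a union bound over polynomially many unit squares and the Borel--Cantelli lemma. Almost surely for large $n$, moving $x$ and $x'$ by at most $\tau^5$ changes $\cL(x,s;x',s+\tau)$ by at most $\tau^2$, uniformly over $B$. The same holds for $\cL'$. Exhausting $R$ by compact sets, we obtain the hypothesis of Lemma \ref{lem:length}, and the lengths agree. The last assertion follows from the two-copy criterion.
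\end{proof}

\section{Putting it all together: the Markov property}\label{sec:markov}

We now prove the main result. One player will compute the heights inside $U$ and another the heights outside. They will communicate only through the heights in the collar.

\begin{theorem}\label{thm:markov}
Assume one of the following.
\begin{enumerate}
\item[(a)] $U$ is a bounded open set with $\overline U\subset\HH$, and $O\subset\HH$ is an open set containing $\partial U$.
\item[(b)] $h_0$ is deterministic, real-valued and continuous, $U=(a,\infty)\times(0,T)$ and $O=(a-\rho,a+\rho)\times(0,T)$, for some $a\in\R$ and $\rho>0$.
\end{enumerate}
Then $\cH_U$ and $\cH_{\HH\setminus U}$ are conditionally independent given $\cH_O$. They are also conditionally independent given the germ $\sigma$-algebra $\bigcap_O\cH_O$.
\end{theorem}

\begin{proof}
We use repeatedly the following elementary fact.
\begin{equation}\label{eq:rect}
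\begin{minipage}{0.85\textwidth}
If $\mathcal X$ and $\mathcal Y$ are conditionally independent given $\cT$, and $\cT'$ is contained in $\mathcal X\vee\cT$ or in $\mathcal Y\vee\cT$, then they are conditionally independent given $\cT\vee\cT'$.
\end{minipage}
\end{equation}
In case (a) this allows us to shrink $O$, so we assume that $\overline O$ is a compact subset of $\HH$.

Let $F$ be a function of finitely many heights in $U$, and $G$ a function of finitely many heights in $\HH\setminus\overline U$. Assume that $|F|,|G|\le1$ and that all the points involved have dyadic coordinates. Since $\fh$ is continuous and $\partial U\subset O$, it suffices to prove that $F$ and $G$ are conditionally uncorrelated given $\cH_O$.

Choose dyadic $s_0<t_0<T$ such that all these points have times in $(s_0,t_0)$. In case (a) we require $s_0>0$ and $\overline U\cup\overline O\subset\R\times(s_0,t_0)$. In case (b) we take $s_0=0$. Let $O_0=O\cap(\R\times(s_0,t_0))$.

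\medskip
\noindent\textbf{Step 1: Dividing the noise.}
Let $\Gamma$ be the part of the boundary of $U$ in $\R^2$ that separates $U$ from $\HH\setminus U$ at times in $[s_0,t_0]$. Thus $\Gamma=\partial U$ in case (a), and $\Gamma=\{a\}\times[0,t_0]$ in case (b). Tile $\R\times[s_0,t_0]$ by squares of dyadic side $\sigma$. Take $\sigma$ so small that every point of $\R\times(0,t_0]$ within $5\sigma$ of $\Gamma$ lies in $O$.

Call a cell \emph{public} if it comes within $3\sigma$ of $\Gamma$. The interior of any other cell lies in $U$ or in $\HH\setminus\overline U$, and we call the cell \emph{inner} or \emph{outer} accordingly. Let $\mathcal P$ be generated by the $\cF_R$ of the public cells, and $\mathcal X$ by those of the inner cells. Let $\mathcal Y$ be generated by those of the outer cells together with $\fh_{s_0}$. By Theorem \ref{thm:noise} and independence in time, $\mathcal P,\mathcal X,\mathcal Y$ are independent. By Theorem \ref{thm:local},
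\begin{equation}\label{eq:public}
\mathcal P\subset\cH_{O_0}.
\end{equation}

\medskip
\noindent\textbf{Step 2: A scheme of finite range.}
Let $L$ be a large integer. Let $\tau=\tau_n$, with $n$ so large that $4\tau^{1/3}\le\sigma$. We define $\tilde\fh_r(z)$ for rational $z\in[-L,L]$ and $r\in\tau\Z\cap[s_0,t_0]$. Set $\tilde\fh_{s_0}=\fh_{s_0}$ and
\begin{equation}\label{eq:scheme}
\tilde\fh_{r+\tau}(z)=\sup\big\{\tilde\fh_r(x)+\cL_{R(z,r)}(x,r;z,r+\tau):x\in\mathbb Q\cap[-L,L],\ |x-z|\le\tau^{1/3}\big\},
\end{equation}
where $R(z,r)=(z-2\tau^{1/3},z+2\tau^{1/3})\times(r,r+\tau)$.

Clearly $\tilde\fh\le\fh$. Fix a compact $B\subset\R\times[s_0,t_0]$ containing $O_0$ and the points used by $F$ and $G$. By Lemma \ref{lem:geo}, if $L$ is large and then $n$ is large, the following holds with probability close to one. All $\fh$-geodesics from time $s_0$ to $B$ stay in $(-L,L)$ and have steps smaller than $\tau^{1/3}$, and every restricted value in \eqref{eq:scheme} equals the unrestricted one. On this event, approximating the positions of an $\fh$-geodesic by rationals shows that $\tilde\fh=\fh$ at all points of $B$ where $\tilde\fh$ is defined. We let $L=L_n\to\infty$ slowly enough that this fails with probability $p_n\to0$.

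\medskip
\noindent\textbf{Step 3: Exchanging information.}
Let $\tilde\cT_r$ be generated by $\mathcal P$ and the values of $\tilde\fh$ in $O$ at times up to $r$. We prove by induction on $r$ that:
\begin{enumerate}
\item[(1)] the values of $\tilde\fh_r$ in $U$ are $\mathcal X\vee\tilde\cT_r$-measurable, and its other values are $\mathcal Y\vee\tilde\cT_r$-measurable;
\item[(2)] $\mathcal X$ and $\mathcal Y$ are conditionally independent given $\tilde\cT_r$.
\end{enumerate}
Both hold at $r=s_0$. Indeed, in case (a) the line at time $s_0$ misses $\overline U\cup\overline O$, and in case (b) the profile $\fh_0$ is deterministic.

The update \eqref{eq:scheme} at $(z,r+\tau)$ takes place in the union $V$ of two horizontally adjacent closed cells. By Theorem \ref{thm:noise}, the restricted lengths it uses are measurable with respect to these two cells. There are two possibilities.

If $V$ meets $\Gamma$, then both cells are public. The inputs $\tilde\fh_r(x)$ lie in $O$, or are deterministic, so the update is $\tilde\cT_r$-measurable.

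If $V$ does not meet $\Gamma$, then it lies on one side of $\Gamma$. By (1), the update is $\mathcal X\vee\tilde\cT_r$-measurable if this side is $U$, and $\mathcal Y\vee\tilde\cT_r$-measurable otherwise.

This proves (1) at time $r+\tau$. To get (2), apply \eqref{eq:rect} first to the new values in $O\cap U$ and then to those in $O\setminus U$.

Let $\tilde F,\tilde G$ be $F,G$ evaluated on $\tilde\fh$. We conclude that for large $n$,
\begin{equation}\label{eq:approx}
\E[\tilde F\tilde G\mid\tilde\cT_{t_0}]=\E[\tilde F\mid\tilde\cT_{t_0}]\,\E[\tilde G\mid\tilde\cT_{t_0}].
\end{equation}

\medskip
\noindent\textbf{Step 4: Passing to the limit.}
Let $\tilde S_n$ be the countable list of random variables generating $\tilde\cT_{t_0}$. Let $S_n$ be the same list with $\fh$ in place of $\tilde\fh$. Then $(S_n,F,G)=(\tilde S_n,\tilde F,\tilde G)$ with probability at least $1-p_n$.

Write $\E[F\mid S_n]=\varphi(S_n)$ and $\E[\tilde F\mid\tilde S_n]=\tilde\varphi(\tilde S_n)$, with $|\varphi|,|\tilde\varphi|\le1$. For every $|\psi|\le1$ we have $|\E[\psi(S_n)(\varphi-\tilde\varphi)(S_n)]|\le4p_n$. It follows that $\E|\varphi(S_n)-\tilde\varphi(\tilde S_n)|\le6p_n$. The same applies to $G$ and to $FG$. By \eqref{eq:approx}, $\operatorname{Cov}(F,G\mid S_n)\to0$ in $L^1$.

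By \eqref{eq:public} and the continuity of $\fh$, the $\sigma$-algebras $\sigma(S_n)$ increase to exactly $\cH_{O_0}$. Martingale convergence gives $\operatorname{Cov}(F,G\mid\cH_{O_0})=0$. In case (a), $O_0=O$. In case (b), let $t_0\uparrow T$ and use martingale convergence again.

The statement for the germ $\sigma$-algebra follows from backward martingale convergence along a decreasing sequence of neighbourhoods.
\end{proof}

\section{Applications}\label{sec:app}

We record two consequences of Theorem \ref{thm:local}. The first describes exactly the information carried by the heights in a box.

\begin{corollary}\label{cor:box}
Let $R$ be a bounded open rectangle with closure in $\HH$, and let $\partial_-R$ be the union of its bottom and its two sides. Then $\cH_R=\cF_R\vee\cH_{\partial_-R}$. Moreover, $\cL$ at times in $(0,T)$ is $\cH_\HH$-measurable.
\end{corollary}

\begin{proof}
Theorem \ref{thm:local} and continuity give $\cF_R\vee\cH_{\partial_-R}\subset\cH_R$. For $q\in R$, follow an $\fh$-geodesic backwards from $q$ until it first meets $\partial R$. This shows that
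\[
\fh(q)=\sup_{p\in\partial_-R}\big(\fh(p)+\cL_R(p;q)\big).
\]
The reverse inclusion now follows from Lemma \ref{lem:length} and the two-copy criterion. For the last claim let $R\uparrow\HH$, so that $\cL_R(p;q)$ eventually equals $\cL(p;q)$.
\end{proof}

A discrete model often contains randomness that a given trajectory never uses, such as the blocked clock rings in an exclusion process. The second consequence says that this randomness cannot affect a limiting landscape. Convergence below is locally uniform, at times in $(0,T)$.

\begin{corollary}
Suppose that $\fh^n,\cL^n,\tilde\cL^n$ are random continuous functions on a common probability space, and that both $(\fh^n,\cL^n)$ and $(\fh^n,\tilde\cL^n)$ converge in law to $(\fh,\cL)$. Then $\cL^n-\tilde\cL^n\to0$ in probability.
\end{corollary}

\begin{proof}
The triples are tight. By Corollary \ref{cor:box}, $\cL=\Psi(\fh)$ almost surely for a Borel map $\Psi$. In any subsequential limit of the triples, the second and third components therefore both equal $\Psi$ of the first.
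\end{proof}

\section{Future directions}\label{sec:fut}

We close with three questions that this paper does not answer.

The exponent in Theorem \ref{thm:peak} is not optimal. The dimension computed in \cite{Bha} suggests that $3+c$ can be replaced by $4-o(1)$. This would suggest that snapshots of $\fh$ at time spacing $\delta$ determine $\cL$ up to an error $\delta^{1/6+o(1)}$.

Theorem \ref{thm:markov} conditions on a neighbourhood of the boundary, or on its germ. Along a full horizontal line the boundary values alone suffice. Along a vertical line we expect that they do not, and it would be interesting to identify the smallest splitting $\sigma$-algebra.

Finally, one would like a description of the conditional law of $\fh$ inside $U$ given the collar. It would be a space-time counterpart of the Brownian Gibbs property, and might characterise the KPZ fixed point.

\end{document}
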